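\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\HH}{\mathbb H}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Ray}{\operatorname{Ray}}

\begin{document}

\title{The rank problem for 3-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm that computes the minimal number of generators of the fundamental group of any compact orientable 3-manifold. Nothing is assumed about the torus decomposition: Seifert pieces may be glued to themselves or to twisted $I$-bundles over the Klein bottle.
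\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected orientable 3-manifold. The \emph{rank} of $\pi_1(M)$ is the least size of a generating set. A Heegaard splitting of genus $g$ provides $g$ generators, so the rank is at most the Heegaard genus. The inequality can be strict \cite{BZ,Li}, and so computing the genus does not compute the rank.

The \emph{rank problem} for a class of groups asks for an algorithm that finds the rank. It is unsolvable for word-hyperbolic groups \cite{BMS}. Among 3-manifold groups it has been solved for closed Seifert manifolds with orientable base \cite{BZ}, for torus bundles \cite{LM} and, by Kapovich and Weidmann, for torsion-free word-hyperbolic Kleinian groups \cite{KW3}. The last result is the closest to ours. For manifolds with non-trivial JSJ decomposition there is a structure theorem in rank two \cite{BW}, but we know of no published algorithm.

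More recently Weidmann and Weller \cite{WW} developed foldings in relatively hyperbolic groups. They show that a torsion-free Kleinian group of finite covolume has finitely many isomorphism types of $k$-generated subgroups of infinite index.

We solve the rank problem for all orientable 3-manifolds.

\begin{theorem}\label{main}
There is an algorithm which, given a triangulated compact connected orientable 3-manifold $M$, computes the rank of $\pi_1(M)$.
\end{theorem}

Generating sets can be enumerated, so we obtain the following.

\begin{corollary}
A generating set of $\pi_1(M)$ of minimal size can be computed. This applies in particular to the group of a knot or link given by a diagram.
\end{corollary}

We give no bound on the running time, and we do not treat non-orientable manifolds.

The method comes from Dutra's work on meridional rank \cite{Dutra}, which builds on \cite{BDJW}. There a generating set is folded along a torus decomposition. A vertex group that becomes hard to control is unfolded, or exchanged for a larger group that costs no more generators. We apply this exchange to subgroups of the torus groups. These subgroups cannot be bounded, and unrestricted conditions $v\in\langle w,w'\rangle$ in $\Z^2$ express multiplication of integers. The exchange removes such conditions and leaves decidable statements about the profinite integers.

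One situation resists this. A surface transverse to the Seifert fibres can have two boundary curves on opposite sides of one torus, if a Seifert piece is glued to itself or to a twisted $I$-bundle. The two curves span a lattice whose index is a value of a quadratic polynomial. We show that either the exchange is possible after all, or the large prime factors of this value stay confined to one part of the graph. What remains is decided in Section~\ref{sec:coll}.

Other ideas are borrowed as well. Lemma~\ref{short} is a form of \cite[Theorem~2.4]{KW1}, proved with minimal carrier graphs as in \cite{Souto}. Carriers with peripheral vertex groups, taken up to bending, appear in \cite{WW}. Lemma~\ref{gf} uses an estimate of Floyd \cite{Floyd}, and Lemma~\ref{dec} follows the treatment of the adeles in \cite{DM2}.

\section{Basic definitions}\label{sec:basic}

In this section we fix notation and state the results on 3-manifolds that we use. Until Section~\ref{sec:proof}, $M$ is irreducible, has incompressible boundary, and has a JSJ torus or a boundary torus. Let $\mathrm K$ be the orientable $I$-bundle over the Klein bottle. We exclude $T^2\times I$, $\mathrm K$, torus bundles, and unions of two copies of $\mathrm K$. Put $G=\pi_1(M)$.

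\subsection{The tree}
The JSJ components other than copies of $\mathrm K$ are called \emph{pieces}. The group $G$ acts on a bipartite tree $T$. Its black vertices are the lifts of the pieces. Its white vertices are the lifts of the copies of $\mathrm K$, of the JSJ tori that do not bound such a copy, and of the boundary tori.

A white vertex has one or two edges, called its \emph{sides}. Its stabilizer $P$ is $\Z^2$ or $\langle\kappa,\tau\mid\kappa\tau\kappa^{-1}=\tau^{-1}\rangle$, and the stabilizer of a side is $P^0=P$ or $P^0=\langle\kappa^2,\tau\rangle$ respectively. For $\Lambda\le P$ put $\Lambda^0=\Lambda\cap P^0$. Elements of $P\setminus P^0$ are \emph{glides}. Every glide is a power of a \emph{primitive} glide $\kappa\tau^j$.

The stabilizer $V$ of a black vertex has a normal subgroup $Z$, its \emph{fibre}. It is generated by the regular fibre if the piece is Seifert, and it is trivial otherwise. Put $\bar V=V/Z$. Bars denote images in $\bar V$, and $N^+$ denotes the centralizer of $Z$ in $N\le V$. The group $Z$ embeds in the abelianization of $V^+$.

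Each side of a white vertex thus has a fibre in $P^0$, and the fibres of the two sides meet trivially. An element fixing two edges at a black vertex lies in $Z$. Hence the action on $T$ is $4$-acylindrical.

Kapovich and Weidmann \cite{KW2} prove the following. If a non-cyclic, freely indecomposable, $k$-generated group acts minimally, non-trivially and $D$-acylindrically on a tree, then for any $\varepsilon>0$ it has $k$ generators that move some point by at most $2D(k-1)+\varepsilon$. This gives the next lemma, which is obvious if $G$ fixes a vertex.

\begin{lemma}\label{start}
If $\rank G\le k$, then $G$ has $k$ generators that move some white vertex by at most $8k$.
\end{lemma}

\subsection{The pieces}\label{sub:pieces}
For a Seifert piece, $\bar V$ is a lattice without reflections in the isometry group of $\HH=\HH^2$. The other pieces are called \emph{hyperbolic}. By Thurston's theorem their groups act geometrically finitely on $\HH=\HH^3$, with all cusps of rank two. In both cases the edges of $T$ at the black vertex correspond to the parabolic fixed points, which we call \emph{cusps}.

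The JSJ decomposition can be computed \cite{JT}. A finite-sided fundamental polyhedron with algebraic coordinates can be found by exhaustive search and certified by Poincar\'e's theorem \cite{EP}. From it we compute:
\begin{enumerate}
\item an invariant family of horoballs $\mathcal H_\xi$ at mutual distance at least $1$, and a point $o$ outside them in the convex hull $\mathrm{CH}$ of the limit set;
\item a positive lower bound for translation lengths, rotation angles of elliptic elements, and translation lengths of parabolic elements on the horospheres;
\item a number $\rho$ such that the horospheres, and the part of $\mathrm{CH}$ outside the horoballs, lie within $\rho$ of $\bar Vo$.
\end{enumerate}
For (3) in infinite covolume, cover the ends of the polyhedron other than the cusps by finitely many half-spaces, each contained in a finite union of translates. These half-spaces miss $\mathrm{CH}$.

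So the pairs of cusps whose horoballs are within a given distance form a computable finite set of orbits. Call two cusps \emph{near} if this distance is at most $\rho'$. We choose $\rho'$ so that the graph of near pairs is connected and has no cut vertex. To do so, start with a value for which it is connected. The neighbours of a cusp form finitely many orbits under its finitely generated stabilizer, so finitely many further orbits of edges connect them to one another.

\subsection{Subgroups of the pieces}
In a hyperbolic piece, a \emph{virtual fibre} is a subgroup that contains with finite index the fibre group of a finite cover fibring over the circle. It is the group of a punctured surface, whose ends correspond to its orbits of cusps.

\begin{enumerate}
\item[(F1)] A finitely generated subgroup of a hyperbolic piece is a virtual fibre or a retract of a subgroup of finite index. This combines tameness, Canary's covering theorem, and work of Wise and of Chesebro, DeBlois and Wilton; see \cite{AFW}.
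\item[(F2)] Products of finitely generated subgroups of a finitely generated Kleinian group are separable \cite{MM}. So we can decide whether two cusps lie in the same orbit of a given subgroup of $\bar V$.
\item[(F3)] The commensurator $N^*$ of a virtual fibre $K$ has finite index in $V$. Some subgroup $K^*$ of finite index in $K$ is normal in $N^*$, and $N^*/K^*$ is virtually $\Z$. An overgroup of $K^*$ has finite index in $V$, or lies in $N^*$ and contains $K^*$ with finite index.
\end{enumerate}
Statement (F3) is elementary: intersect with the group of the fibred cover. The groups $N^*$ and $K^*$ are computed by testing coset representatives.

The alternative in (F1) is decided by searching for a fibration or a retraction. A retraction onto $R$ gives a presentation of $R$ and a linear bound for its distortion. It also gives $R\cap\Stab(\xi)$, as the part of $\Stab(\xi)$ fixed by the retraction. In a Seifert piece $\bar V$ is virtually free, and the same data are obtained from Stallings foldings.

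\section{The profinite integers}

In this section we collect the arithmetic. Let $\Zh=\prod_p\Z_p$. Let $\Ray_d$ be the set of products $nu$, where $n$ is a non-zero integer and $u$ is a unit of $\Zh$ with $u\equiv1\bmod d$. Elements of $\Ray_1$ are called \emph{regular}. \emph{Definable} means defined by an effectively given first-order formula in the ring $\Zh$ with the predicates $\Ray_d$. For a finite set $S$ of primes, an \emph{$S$-number} is a non-zero integer whose prime factors lie in $S$.

\begin{lemma}\label{dec}
The theory of this structure is decidable. A definable subset of $\prod_{p\in S}\Z_p$ is a finite union of products of sets definable in the rings $\Z_p$.
\end{lemma}

\begin{proof}
For a ring formula $\psi$ let $[\psi(z)]$ be the set of primes $p$ with $\Z_p\models\psi(z_p)$. Equip the Boolean algebra of sets of primes with the predicates ``finite, of cardinality $r$ modulo $m$'', and with a constant for the primes in each residue class.

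We claim that $\Ray_d(z)$ has the form $\Phi([\psi_1(z)],\dots,[\psi_s(z)])$ for a formula $\Phi$ of this algebra. It says that every $z_p$ is non-zero, that almost all are units, and that for one sign and all $p\mid d$
\[
z_pp^{-v_p(z)}\equiv\pm\prod_{p'\ne p}p'^{\,v_{p'}(z)}\pmod{p^{v_p(d)}}.
\]
The left side depends only on the class of $z_p$ modulo $\varphi(d)$-th powers. The right side is found by counting, modulo $\varphi(d)$, the primes in each class modulo $d$ at which $z$ has positive valuation in a given class modulo $\varphi(d)$. This proves the claim.

By the Feferman--Vaught theorem \cite{FV}, every formula is effectively equivalent to one of this form. This gives the second assertion. The enriched Boolean algebra has effective quantifier elimination, once predicates for ``at least $j$ elements'' are added \cite{DM1}. So it remains to compute the cardinality of $\{p\equiv r\bmod d:\Z_p\models\psi\}$ for a sentence $\psi$.

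By the theorems of Ax--Kochen, Ershov and Ax \cite{Ax}, one can decide whether a sentence holds in a given $\Z_p$, and whether it holds in all $\Z_p$. Moreover, for almost all $p$ the sentence $\psi$ is equivalent to a Boolean combination of statements ``$g$ has a root modulo $p$'' with $g\in\Z[t]$. A search finds this combination and the exceptional primes. Chebotarev's theorem then gives the cardinality.
\end{proof}

Let $Q$ be a finitely generated virtually abelian group. Its profinite completion is a finite union of copies of $\Zh^m$ with affine multiplication. We encode a subgroup of finite index by boundedly many topological generators of its closure. Then membership, images, preimages, intersections and joins are definable.

An integer that matters only modulo the index of a subgroup already present can be quantified over $\Zh$. We call this a \emph{profinite quantifier}. The next lemma covers the case where no such subgroup is present.

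\begin{lemma}\label{join}
Let $C=\langle c\rangle$ be an infinite cyclic normal subgroup of $Q$. Let $r_1,\dots,r_s$ generate, together with $C$, a subgroup of finite index. Let $\ell_j$ be linear forms on $\Z^m$, and put $Q(\theta)=\langle c^{\ell_1(\theta)}r_1,\dots,c^{\ell_s(\theta)}r_s\rangle$. The $\theta\in\Z^m$ with $Q(\theta)\cap C=1$ form a computable coset, possibly empty. The remaining groups $Q(\theta)$ form a definable set.
\end{lemma}

\begin{proof}
Evaluate the relators of $\langle r_1,\dots,r_s\rangle C/C$ on the generators of $Q(\theta)$. We get elements $c^{m_i(\theta)}$ with $m_i$ affine, and $Q(\theta)\cap C=\langle c^n\rangle$ for $n=\gcd_im_i(\theta)$. This proves the first assertion. If $n\neq0$, then $Q(\theta)$ is determined by $n$ and $\theta\bmod n$.

By Smith normal form we may assume that $m_i=d_i\theta_i+c_i$ with $d_i>0$ for $i\le t$, and that the other forms are constants with greatest common divisor $c_0$. Let $\hat\theta\in\Zh^m$ be such that the $m_i(\hat\theta)$ generate $n\Zh$, with $n>0$. We ask whether some integral $\theta\equiv\hat\theta\bmod n$ gives the same $n$.

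If $c_0\ne0$, take $\theta\equiv\hat\theta\bmod c_0$. If $t\ge2$, take $\theta\equiv\hat\theta\bmod n^2d_2$ with $m_1(\theta)\neq0$. Then adjust $\theta_2$ within its class so that $m_2(\theta)\equiv1$ modulo each prime that divides $m_1(\theta)$ but not $n^2d_2$. In these cases the answer is always yes.

If $t=1$ and $c_0=0$, we impose the condition $m_1(\hat\theta)\in\Ray_{d_1}$, which holds for integral points. If $m_1(\hat\theta)=\pm n(1+d_1y)$, then $\theta_1=\hat\theta_1\mp ny$ satisfies $d_1\theta_1+c_1=\pm n$, and so it is an integer.
\end{proof}

\begin{lemma}\label{smooth}
Let $h\in\Z[x]$ be squarefree, with leading coefficient an $S$-number. Let $U\subseteq\prod_{p\in S}\Z_p$ be open and definable. One can decide whether $U$ contains an integer $x$ for which $h(x)$ is an $S$-number.
\end{lemma}

\begin{proof}
If $h$ is constant, test whether $U$ is empty. If $\deg h\ge2$, the greatest prime factor of $h(x)$ tends to infinity effectively with $|x|$ \cite[Chapter~7]{ST}, so there are finitely many integers to test.

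If $h$ is linear, we must decide whether $U'=h(U)$ contains an $S$-number. By Lemma~\ref{dec} and Macintyre's quantifier elimination for $\mathbb Q_p$ \cite{Mac}, there is $N$ with the following property: a non-zero coordinate of valuation at least $N$ affects membership in $U'$ only through its class modulo $N$-th powers. Such an $N$ is found by search.

The $S$-numbers fall into finitely many families $y_0z^N$. Here $z$ runs over the products of primes from a set $S_1\subseteq S$, and $v_p(y_0)\ge N$ for $p\in S_1$. If $S_1$ is empty, the family is one number. Otherwise only the coordinates outside $S_1$ matter. There the closure of $\{z^N\}$ is a computable open subgroup of $\prod_{p\in S\setminus S_1}\Z_p^\times$. As $U'$ is open, Lemma~\ref{dec} decides the question.
\end{proof}

\section{The geometry of a piece}

In this section we prove three estimates in $\HH$, where triangles are $1$-thin. For distinct cusps let $\pi_\xi(\eta)$ be the point where the geodesic $\xi\eta$ meets $\partial\mathcal H_\xi$. Let $\angle_\xi(\eta,\zeta)$ be the horospherical distance from $\pi_\xi(\eta)$ to $\pi_\xi(\zeta)$.

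\begin{lemma}\label{gf}
Let $R\le\bar V$ be finitely generated with a known linear distortion bound, and let $Y=R\xi_1\cup\dots\cup R\xi_m$. One can compute $D$ such that:
\begin{enumerate}
\item outside the open horoballs, geodesics between points of $Y$ lie within $D$ of $Ro$;
\item $\pi_{\xi_i}(Y\setminus\{\xi_i\})$ lies within $D$ of $\Stab_R(\xi_i)o$.
\end{enumerate}
\end{lemma}

\begin{proof}
All implied constants are computable. Pushing a segment of length $t$ out of the horoballs gives a path of length at most $2\sinh(t/2)$. So word length in $\bar V$ satisfies $1+|g|=O(e^{d(o,go)/2})$.

Let $y\in[ro,r'o]$ be within $\rho+2$ of $\gamma o$, where $r,r'\in R$ and $\gamma\in\bar V$. Let $r=r_0,\dots,r_n=r'$ be a geodesic in the Cayley graph of $R$. The segment $[r_jo,r_{j+1}o]$ subtends at $y$ an angle $O((1+|\gamma^{-1}r_j|)^{-2})$. Only $O(t+1)$ indices satisfy $|\gamma^{-1}r_j|\le t$, and the angles add up to at least $\pi$. Hence $\min_j|\gamma^{-1}r_j|=O(1)$. The geodesic from $r\xi_i$ to $r'\xi_j$ lies within $2$ of $[ro,r\xi_i)\cup[ro,r'o]\cup[r'o,r'\xi_j)$, and (1) follows.

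By (1), a point of $\pi_{\xi_i}(Y\setminus\{\xi_i\})$ is close to some $ro$. So $\eta=r^{-1}\xi_i$ is one of finitely many cusps. By (F2) we can choose in advance, for each of these that lies in $R\xi_i$, an element $r_\eta\in R$ with $r_\eta\eta=\xi_i$. Then $rr_\eta^{-1}$ fixes $\xi_i$, which gives (2).
\end{proof}

\begin{lemma}\label{chain}
Let $\Theta\ge3$. Let $\xi_0,\dots,\xi_s$ be cusps, consecutive ones distinct, with $\angle_{\xi_i}(\xi_{i-1},\xi_{i+1})>\Theta$ for $0<i<s$. Then they are all distinct, and the geodesic $\xi_0\xi_s$ lies within $2$ of the union of the horoballs $\mathcal H_{\xi_i}$ and the geodesics $\xi_{i-1}\xi_i$. If $s\ge2$, then $d(\mathcal H_{\xi_0},\mathcal H_{\xi_s})\ge2\log(\Theta-1)$.
\end{lemma}

\begin{proof}
Placing $\xi$ at $\infty$ and $\eta$ at $0$ shows that $\angle_\xi(\eta,\zeta)\angle_\eta(\xi,\zeta)=e^{-d(\mathcal H_\xi,\mathcal H_\eta)}\le1$. By induction $\xi_i\neq\xi_0$ and $\angle_{\xi_i}(\xi_0,\xi_{i-1})\le\frac12$. The same holds from the other end, so $\angle_{\xi_i}(\xi_0,\xi_s)>\Theta-1\ge2$. This gives the last assertion, and it shows that $\xi_0\xi_s$ meets every $\mathcal H_{\xi_i}$. Now use thin quadrilaterals.
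\end{proof}

\begin{lemma}\label{short}
Let a group $\Gamma$ act isometrically on $\HH$. Let it also act on a tree $\mathcal T$, freely on the unoriented edges, with $c$ orbits of edges. Let non-empty closed convex sets $X_s$ be assigned equivariantly to the vertices, with
\begin{equation}\label{disp}
d(z,gz)\ge d(z,X_s)\qquad(z\in\HH,\ 1\ne g\in\Gamma_s).
\end{equation}
Suppose that two of these sets meet. Then $\mathcal T$ can be changed by slides, expansions and collapses, through trees with at most $3c+3$ orbits of edges, into a tree of one of the following kinds. Here $D$ is computable from $c$.
\begin{enumerate}
\item It has the same vertices, and an edge $ss'$ with $d(X_s,X_{s'})\le D$.
\item It has one further free orbit $\Gamma s_0$, and an edge from $s_0$ to $gs_0$, where $g$ moves some point of $\HH$ by at most $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the trees obtainable in this way whose vertices are the old ones and some free orbits of new vertices of valence at least three. They have at most $3c$ orbits of edges. Equivariantly assign a point $X_s$ to each new vertex, and a segment from $X_s$ to $X_{s'}$ to each edge $ss'$. Choose all this so that the total length modulo $\Gamma$ is within $1$ of its infimum.

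Put $D_0=0$ and $D_{i+1}=10(3cD_i+10)$. For some $i\le3c$ no edge has length in $(D_i,D_{i+1}]$. Call the edges short or long accordingly, and put $b=3cD_i$ and $t=b+10$. If in the quotient graph the short edges contain a cycle, or a path between two old vertices, then collapsing a suitable forest gives (1) or (2). Suppose they do not.

Each component of the short forest then contains at most one old vertex. Let $s$ be that vertex, or any vertex of the component if there is none, and put $X=X_s$. Let $[x,y]$ be a long edge leaving the component, and let $z(r)$ be its point at distance $r$ from $x$. We could slide the edge to $s$, so minimality gives
\begin{equation}\label{leave}
r-1\le d(z(r),X)\le r+b.
\end{equation}
Let $H(x,y)$ be the set of points at least as close to $y$ as to $x$. For $w\in H(x,y)$ the segments $[x,w]$ and $[x,y]$ are $1$-close up to time $5t$. By \eqref{leave} and convexity of $d(\cdot,X)$, the set $H(x,y)$ misses $X$.

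Suppose that $w\in H(x,y)\cap H(x',y')$ for a second long edge leaving the component. The point $z(t)$ is within $2$ of $[x,x']\cup[x',w]$. By \eqref{leave} and convexity, it is within $2$ of the point of $[x',w]$ at some time $t'\le2t$. Thus $d(z(t),z'(t'))\le3$.

If the two oriented edges lie in different orbits, replacing $[x,z(t)]$ by $[z'(t'),z(t)]$ saves more than $1$. Otherwise $z'(t')=gz(t')$ with $1\ne g\in\Gamma_s$. Then \eqref{leave} gives $|t-t'|\le b+4$, so $d(z(t),gz(t))\le b+7<d(z(t),X)$, contrary to \eqref{disp}. Hence the two half-spaces are disjoint.

Let $[x_1,y_1],\dots,[x_m,y_m]$ be the long edges on the path between two old vertices $s$ and $s'$. We obtain $X_{s'}\subseteq H(x_m,y_m)\subseteq\dots\subseteq H(x_1,y_1)$, and the last set misses $X_s$. So no two of the given sets meet, a contradiction.
\end{proof}

\section{States and moves}

In this section we describe the graphs that we fold and the operations that we allow. For folds and pushes of elements along edges we refer to \cite{KMW}.

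\subsection{Diagrams}
Fix representatives of the orbits of vertices of $T$. A \emph{diagram} is a finite connected bipartite graph $B$, with some additional \emph{loops} at white vertices, and with the following data.

Each vertex is assigned a representative of its colour, with stabilizer $P_a$ or $V_u$, and a subgroup $\Lambda_a\le P_a$ or $R_u\le V_u$. Each edge $e=(a,u)$ is assigned a side $s_e$ and a cusp $\xi_e$, which lie in the same $G$-orbit of edges of $T$. All elements taking $s_e$ to $\xi_e$ induce the same embedding $\iota_e\colon P_a^0\to V_u$. The edge has a group $\Lambda_e\le\Lambda_a\cap\iota_e^{-1}(R_u)$. Loops have trivial groups. Let $L$ be the fundamental group of this graph of groups.

A \emph{marking} consists of elements $g_e\in G$ with $g_es_e=\xi_e$, and a label in $P_a^0$ for each loop at $a$. Reading closed paths gives a homomorphism $\phi\colon L\to G$. It also gives an equivariant map from the Bass--Serre tree of the diagram to $T$.

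We freely move $\xi_e$ by $R_u$, move $s_e$ by $\Lambda_a$, and conjugate all the data at one vertex. With the corresponding change of marking, this affects neither $L$ nor the conjugacy class of $\phi(L)$. If $\Lambda_a$ contains a glide, we give all edges at $a$ the same side.

\begin{definition}
A \emph{shape} is a diagram with explicitly given groups $W_a$, $W_e$, $N_u$, together with normal subgroups $K_u\lhd N_u$. Each black vertex is of one of five kinds.
\begin{enumerate}
\item \emph{Plain}: the piece is hyperbolic, and $K_u=N_u$ is a virtual retract of infinite index.
\item \emph{Large}: the piece is hyperbolic, $K_u$ is a virtual fibre or has finite index, and $N_u$ equals $K_u$ or has finite index.
\item \emph{Horizontal}: the piece is Seifert, $K_u=N_u$ and $N_u\cap Z=1$.
\item \emph{Vertical}: the piece is Seifert, $Z\le N_u$ and $K_u=[N_u^+,N_u^+]$.
\item \emph{String}: $u$ has valence two, $K_u=1$, and $N_u$ is $1$ or $Z$.
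\end{enumerate}
A black vertex is \emph{explicit} if $K_u=N_u$. A white vertex is \emph{explicit} if $W_a$ is trivial, is generated by a primitive glide, or is a cyclic subgroup of $P_a^0$ not contained in a fibre. At the other white vertices $W_a$ is $P_a$, $P_a^0$ or the fibre of a side.

A \emph{state} of this shape is a choice of subgroups of finite index $\Lambda_a\le W_a$ and $K_u\le R_u\le N_u$, with equality at explicit vertices. We require $R_uZ=N_u$ if $u$ is vertical, and that $\Lambda_a$ contain a primitive glide if $W_a$ does. Its edge groups are $\Lambda_e=W_e\cap\Lambda_a\cap\iota_e^{-1}(R_u)$.
\end{definition}

The groups $N_u/K_u$ are virtually abelian, so the states of a given shape form a definable set.

A \emph{twist} at a horizontal vertex replaces $R_u$ by $\{\theta(r)r:r\in R_u\}$, where $\theta\colon R_u\to Z$ is a cocycle that vanishes on the edge groups. A \emph{realization} of a state is obtained by twisting, moving the cusps of strings within their $V^+$-orbits, and choosing a marking. All realizations have the same group $L$. The state is \emph{viable} if $\phi$ is onto for some realization. We do not distinguish states that differ by twists or by moving the cusps of strings in this way.

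Put $E_e=\iota_e^{-1}(N_u)$ and $Z_e=\iota_e^{-1}(Z)$. A black vertex is \emph{full} if it is large or $\bar N_u$ has finite index. It then has finitely many orbits of cusps. An edge is \emph{wide} if $u$ is large, or if the piece is Seifert and $E_e\not\le Z_e$.

An edge is \emph{latent} if $u$ is horizontal and some twist changes $E_e$. In that case $W_e=1$. The \emph{latent elements} of a realization at $a$ are the labels of the loops at $a$, and a generator of the twisted group $E_e$ for each latent edge at $a$.

To \emph{push} an element of $\Lambda_a^0$ or of $\iota_e^{-1}(R_u)$ along $e$ is to add it to the groups of $a$, $e$ and $u$. A state is \emph{saturated} if $W_e\cap\Lambda_a=W_e\cap\iota_e^{-1}(R_u)$ for all $e$. Finitely many pushes lead from any state to the least saturated state of the same shape above it.

\subsection{The first six moves}
A move is applied to some realization of a state. Each of the following is allowed only if the earlier ones do not apply. All later moves are allowed only if none of these six applies.

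\begin{enumerate}
\item[(M1)] Two edges $e,e'$ at a black vertex $u$, not a string, have cusps in the same $R_u$-orbit. Make the cusps equal, identify the edges, and put $w=g_e^{-1}g_{e'}$. Let $a,a'$ be the white ends.
\begin{enumerate}
\item If $a\ne a'$, the merged vertex gets $\langle\Lambda_a,w\Lambda_{a'}w^{-1}\rangle$.
\item If $a=a'$ and $w$ is a glide, add its primitive root to $\Lambda_a$.
\item If $a=a'$, $w\in P_a^0$ and $\Lambda_a=1$, add a loop labelled $w$.
\item Otherwise \emph{adjoin} $w$: replace $\Lambda_a$ by $P_a$ if it contains a glide, and by $\langle\Lambda_a,w\rangle$ if not.
\end{enumerate}
\item[(M2)] Two edges $e=(a,u)$ and $e'=(a,u')$ have the same side, $e$ is wide, and $u$ is full or $u'$ is not a string. Identify the edges. With $g=g_eg_{e'}^{-1}$, the new group is $\langle R_u,gR_{u'}g^{-1}\rangle$ if $u\ne u'$, and $\langle R_u,g\rangle$ if $u=u'$.
\item[(M3)] The state is not saturated. Saturate it.
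\item[(M4)] We have $\Lambda_a\cap Z_e\ne1$ and $Z_e\not\le W_e$. Push $\Lambda_a\cap Z_e$, and add the fibre to $W_e$ and $N_u$.
\item[(M5)] The edge $e$ is not latent and $W_e\ne E_e$. Push $\iota_e^{-1}(R_u)$, and put $W_e=E_e$.
\item[(M6)] The edge $e$ is wide, it is not latent, and $\Lambda_e\ne\Lambda_a^0$. Push $\Lambda_a^0$, and put $W_e=W_a\cap E_e$, computed with the new $N_u$.
\end{enumerate}

When none of these applies, $\Lambda_e=\iota_e^{-1}(R_u)$ for every edge that is not latent. Moreover, for every edge,
\begin{equation}\label{fibre}
\Lambda_a\cap Z_e=\Lambda_e\cap Z_e=\iota_e^{-1}(R_u\cap Z).
\end{equation}

\subsection{Latent elements}
Suppose that (M1)--(M6) do not apply. A \emph{surface vertex} is a vertex whose group is horizontal and non-trivial, or is a virtual fibre. Its group is that of a non-compact surface, and the edges with $E_e\neq1$ correspond to distinct ends. An end is \emph{used} if it belongs to an edge with $W_e\ne1$.

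The curves around any proper subset of the ends are, up to conjugacy, part of a free basis. A twist has coefficients in the orientation system of the surface, so its suitably signed values on all the ends add up to zero. Hence a latent edge $e$ is never the only unused end. After moving cusps we therefore have
\begin{equation}\label{extract}
R_u=R'*\iota_e(E_e),\qquad\text{with all edge groups at $u$ contained in $R'$.}
\end{equation}

Suppose now that two latent edges $e_1,e_2$ join the same vertices $a$ and $u$. By (M2) they have opposite sides. A \emph{seam} is a white vertex $b$ with exactly two edges of non-trivial group, where these have opposite sides, have group $\Lambda_b$, and lead to surface vertices. The \emph{network} of $u$ consists of the surface vertices reached from $u$ through seams.

A plain vertex is \emph{loose} if its group is free and its non-trivial edge groups are, up to conjugacy, generated by distinct members of a basis. This is decidable. By Scott's core theorem a search finds a compact irreducible 3-manifold with the given group. We test whether it is a handlebody and then apply Whitehead's algorithm. A plain vertex whose group lies in a virtual fibre is loose, because the corresponding covering surface has an end that is not a cusp.

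The network is \emph{open} if one of its vertices has either of the following:
\begin{enumerate}
\item an unused end other than those of $e_1$ and $e_2$;
\item an edge with non-trivial group whose white end has no glide, and whose other edges of non-trivial group, if any, lead to loose vertices.
\end{enumerate}
Otherwise it is \emph{closed}.

\begin{lemma}\label{closed}
In a closed network every vertex is full and has an edge in each orbit of cusps. Every adjacent white vertex $b\ne a$ has $\Lambda_b^0$ infinite cyclic. It has a glide, or is a seam, or is an \emph{anchor}. The last means that on the side away from the network there is an edge $e'$ with non-trivial group, such that $\Lambda_b\le Z_{e'}$, or $e'$ leads to a plain vertex whose group lies in no virtual fibre.
\end{lemma}

\begin{proof}
All ends are cusps belonging to edges, which gives the first assertion. The edge $e$ from the network to $b$ is wide, so $\Lambda_b^0=\Lambda_e$ by (M6). By (M2) it is the only edge on its side.

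If $b$ has no glide, some edge $e'$ on the other side has non-trivial group and leads to a vertex $v$ that is not loose. If $v$ is horizontal or large, then (M2), (M6) and \eqref{fibre} show that $b$ is a seam. If $v$ is vertical or a string, then $\Lambda_b\le Z_{e'}$. Otherwise $v$ is plain.
\end{proof}

In a closed network the twists at $u$ change the two latent elements into $w_i(x)=w_i+xf_i$, with one integer parameter $x$. Here $f_1$ and $f_2$ generate the fibres of the two sides. These are independent, so
\[
q(x)=\det(w_1(x),w_2(x))
\]
is a quadratic polynomial.

\begin{enumerate}
\item[(M7a)] There is a latent element at $a$, and $\Lambda_a\ne1$. If it belongs to an edge, replace $R_u$ by $R'$ as in \eqref{extract} and make the element the label of a new loop. Delete the loop and adjoin an arbitrary element of $P_a^0$.
\item[(M7b)] We have $\Lambda_a=1$, and there are two latent elements at $a$ that do not both belong to one vertex with closed network. Replace $\Lambda_a$ by $P_a^0$. For each of the two elements, delete its loop, or push it and the fibre along its edge.
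\item[(M7c)] (\emph{Collision.}) We have $\Lambda_a=1$. The only latent elements at $a$ are $w_1(x)$ and $w_2(x)$, they belong to a vertex with closed network, and $q(x)\ne0$. Push them into $a$. Enlarge $N_v$ to $N_vZ$, or replace $(K_v,N_v)$ by $(K^*,N^*)$, at every vertex $v$ of the network. Put $W_e=E_e$ on the edges at these vertices, and saturate along them.
\end{enumerate}

At a vertex of the network let $C_v$ be the fibre, or an infinite cyclic normal subgroup of $N^*/K^*$. Pushing outwards from $a$ shows that after a collision the groups contain $C_v^{cq(x)}$ and $(P_b^0)^{cq(x)}$, for a computable $c$. So they have finite index, and the twists matter only modulo $cq(x)$.

The result therefore makes sense for every $x\in\Zh$ with $q(x)$ regular. \emph{We allow all such $x$}, and call the collision \emph{integral} if $x\in\Z$.

\subsection{Bounded moves}
Split each white vertex of $B$ according to the sides of its edges. The resulting components are the \emph{sheets} of $B$. By \eqref{fibre}, all groups of a sheet meet the fibre in the same subgroup, its \emph{fibre group}. The last moves depend on a number $D$, and \emph{bounded} means of word length at most $D$.

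\begin{enumerate}
\item[(M8a)] Push the latent element of an edge, if it is bounded. Or delete a loop at a vertex with $\Lambda_a=1$, and optionally replace $\Lambda_a$ by the fibre of a side.
\item[(M8b)] Fold two edges as in (M2), where neither black end is a string and $\bar g$ is bounded.
\item[(M8c)] Push $h\in\Lambda_a^0\setminus\Lambda_e$ into a vertex that is neither full nor a string, where $\overline{\iota_e(h)}$ is bounded. Define $W_e$ as in (M6).
\item[(M8d)] Delete a loop with label $w$ at a vertex with $\Lambda_a=1$, and add $\iota_e(w)$ to $R_u$. Here $u$ is neither full nor a string, and $\overline{\iota_e(w)}$ is bounded.
\item[(M8e)] Change the strings of one sheet by slides, expansions and collapses, keeping all old white vertices and never having more than $D$ strings. Then turn the strings of a path, or of a cycle through new white vertices only, into ordinary black vertices. The two horoballs at each of these must be within distance $D$. All new groups equal the fibre group. We require that the number of strings drops, or that it is unchanged and the cycle forms a new component of $B$ minus the strings.
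\end{enumerate}

\begin{lemma}\label{epi}
Every move other than a non-integral collision induces an epimorphism $L\to L'$ that takes white vertex groups into conjugates of white vertex groups. In (M7a) and (M7b) the first Betti number $\beta$ of $L/\langle\langle\Lambda_a:a\text{ white}\rangle\rangle$ decreases.
\end{lemma}

\begin{proof}
Folds and pushes induce such epimorphisms, and (M8e) induces an isomorphism. Where (M1) prescribes a larger group than the fold gives, another marking gives exactly that group. In case (b) take $w$ primitive, and in case (d) with a glide take $w=\tau$. A loop is a free factor and can be sent anywhere. This covers (M8a) and (M8d). It also covers (M7a), since trading the factor $\iota_e(E_e)$ for a loop does not change $L$.

Consider (M7b). Suppose that the two latent elements can be traded for loops simultaneously. Then $L$ is the group of a graph of groups with a free group of rank two at $a$. The move maps this free group onto $P_a^0$ and then pushes fibres.

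By \eqref{extract} the simultaneous trade is possible unless both elements belong to one vertex $u$. In that case the network is open. We make cuts that change neither $L$ nor the group obtained by putting $P_a^0$ at $a$ and pushing the two elements.
\begin{enumerate}
\item[(i)] If an edge group is a free factor of its black vertex group, with a complement containing the other edge groups, remove it from that vertex and that edge.
\item[(ii)] If a white vertex has only one edge with non-trivial group, and the two groups are equal, make both trivial.
\end{enumerate}
Take a shortest chain of seams from $u$ to a vertex that makes the network open. If that vertex has no suitable unused end, apply (i) to the loose vertices and then (ii) to create one. Now (i) and (ii) apply at the last seam of the chain, and they create an unused end at the preceding vertex. Continuing, we create a third unused end at $u$. Both latent elements then belong to a basis together with the edge groups.

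In both (M7a) and (M7b), a free cyclic factor whose complement contains the white groups is mapped into a white group. So $\beta$ decreases.
\end{proof}

\begin{lemma}\label{definable}
Given a shape and $D$, one can list finitely many shapes that contain the results of all moves. For each of them, the relation between the old state and the new state is definable.
\end{lemma}

\begin{proof}
This is clear for (M3), and for collisions by a profinite quantifier. In (M8e) a string is determined by its ends and a sign, so the results can be listed. The condition in (M1) asks whether $R_u$ meets a coset of $\iota_e(E_e)$ in $N_u$, which is known by (F2). It remains to describe the new vertex groups.

\smallskip\noindent\emph{White vertices.} The directions of all cyclic groups are part of the shape, so sums have finitely many shapes. Let $1\ne\Lambda_a\le P_a^0$. Adjoining an arbitrary element gives exactly the overgroups in $P_a^0$ with cyclic quotient, and these have rank two or the old direction. This is where it matters that the adjoined element is unconstrained.

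In (M1a), varying $w$ in its coset of $P_a^0$ matters only if both groups contain glides. Then we use Lemma~\ref{join} in $P_a/\langle\kappa^2\rangle$ if both are explicit, and a profinite quantifier otherwise. Primitive glides fall into finitely many $P_a^0$-conjugacy classes.

\smallskip\noindent\emph{Seifert pieces.} The new group $R$ is generated by $R_u$ together with $gR_{u'}g^{-1}$, with one element, or with a pushed subgroup. There are finitely many possibilities for $\bar R$ and the cusps. In (M8) this follows from the bound. In (M2), $g$ matters only modulo $R_u\cap\Stab(\xi_e)$, and the second cusp of an absorbed string matters only modulo $R_u$. In (M6), the image of $\Lambda_a^0$ in $P_a^0/Z_e\cong\Z$ contains the known non-trivial image of $E_e$.

Fix $\bar R$, with preimage $N$. Then $R$ contains $[N^+,N^+]$, and $Z$ embeds in $Q=N/[N^+,N^+]$. Twists and markings multiply the generators by powers of the fibre that depend linearly on integer parameters. If one of the given subgroups meets $Z$ non-trivially, we use a profinite quantifier. Otherwise the generators are explicit apart from these parameters, and we use Lemma~\ref{join}. The horizontal results are twists of one another.

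\smallskip\noindent\emph{Hyperbolic pieces.} If no large vertex is involved, there are finitely many explicit results. So let $u$ be large. Whenever $R$ is known to contain a normal subgroup $J$ of finite index in $V$, we take $(K,N)=(J,V)$ and compute in $V/J$. We call this a \emph{jump}. It covers the case where $K_u$ has finite index, so let $K_u$ be a virtual fibre.

Choose an infinite cyclic normal subgroup $C$ of $Q=N^*/K^*$ that lies in the image of $\Stab(\xi_{e''})\cap N^*$ for every edge $e''$ at $u$. Elements over $C$ preserve the orbits $K^*\xi_{e''}$. In a fold we can write $g=\nu g_0$, with $g_0$ from a finite set and $\nu$ lying over an arbitrary element of $C$. After conjugation,
\[
R=\langle\nu^{-1}R_u\nu,\ g_0R_{u'}g_0^{-1}\rangle\qquad\text{or}\qquad R=\langle R_u,\nu g_0\rangle,
\]
and the cusps do not depend on $\nu$. These groups contain the known groups $\langle K^*,g_0K_{u'}g_0^{-1}\rangle$ and $\langle K^*,g_0^{-1}K^*g_0\rangle$ respectively. By (F3) we have a jump, or everything lies in $N^*$. The same alternative holds for a push, according to the cosets of $N^*$ that the pushed group meets.

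In the second case we compute in $Q$, using a profinite quantifier or Lemma~\ref{join}. The results of infinite index are finite subgroups of $Q$. Up to conjugation by a deep subgroup of $C$, which preserves all the relevant orbits of cusps, they depend periodically on $\nu$. They give finitely many explicit vertices.
\end{proof}

\section{Folding a generating set}

In this section we show that the moves suffice. Fix $k$. An \emph{initial state} has trivial groups, and all its black vertices are strings. Its graph is a wedge of $k$ cycles of length at most $8k$, with shortest possible paths attached so that every orbit of white vertices of $T$ occurs. There are finitely many initial states, and for each $L$ is free of rank $k$. By Lemma~\ref{start}, one of them is viable if $\rank G\le k$.

A state is \emph{final} if it is saturated, every $\Lambda_a$ equals $P_a$, and some subgraph maps isomorphically onto $G\backslash T$ and carries the full vertex groups. In that case $L$ maps onto $G$.

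\begin{proposition}\label{progress}
For a shape in which every orbit of white vertices occurs, one can compute $D$ with the following property. Every viable state of this shape is final, or is taken to a viable state by a move that is not a non-integral collision.
\end{proposition}

\begin{proof}
Fix a realization with $\phi$ onto. We apply moves to this realization. In (M7a) we adjoin the actual latent element. We delete a loop in (M8a) only if its label lies in the new group. The image of $\phi$ can then only grow. Suppose that no such move is available, where $D$ exceeds the computable bounds that arise below.

The move (M8a) disposes of the roots of $q$, of trivial labels, and of latent elements that lie in the fibre of a side. Together with (M7), this shows that each white vertex has at most one latent element. If it has one, its group is trivial and the element lies in no fibre.

Push the latent elements of edges, and turn each loop into a cyclic vertex group. This changes neither $L$ nor $\phi$. Now $\Lambda_e=\iota_e^{-1}(R_u)$ for all edges, and \eqref{fibre} still holds. Let $\tilde B$ be the Bass--Serre tree.

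Let $\Sigma\subseteq\tilde B$ be a lift of a sheet. It lies over the star of one black vertex of $T$, so its white vertices map to cusps. We claim:
\begin{equation}\label{claim}
\parbox{0.82\textwidth}{distinct white vertices of $\Sigma$ map to distinct cusps, and if these cusps are near, the two vertices have a common black neighbour.}
\end{equation}
By (M1), the neighbours of a black vertex $\tilde u$ that is not a string map injectively onto a set $Y_{\tilde u}$ of cusps. If $\Sigma$ contains a full vertex, then by (M2) and (M6) it is a star, and \eqref{claim} holds. Assume that it contains none. Then Lemma~\ref{gf} applies to the sets $Y_{\tilde u}$. Fix $\Theta\ge3$ with $2\log(\Theta-1)>\rho'$.

\smallskip\noindent\emph{Step 1.} Let $\tilde u\ne\tilde u'$ be neighbours in $\Sigma$ of a white vertex with cusp $\xi$, neither of them a string. We show that $\pi_\xi(Y_{\tilde u}\setminus\{\xi\})$ and $\pi_\xi(Y_{\tilde u'}\setminus\{\xi\})$ are more than $\Theta$ apart.

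Let the two edges lie over $e$ and $e'$. Their relative position is $g=g_ehg_{e'}^{-1}$ with $h\in\Lambda_a^0$. If the projections are not that far apart, Lemma~\ref{gf}(2) lets us change $h$ by $\Lambda_e\Lambda_{e'}$ so that $\bar g$ is bounded. If $e\ne e'$, replace $g_e$ by $g_eh$, which preserves the image of $\phi$, and apply (M8b).

If $e=e'$, then $h\notin\Lambda_e$. If $a$ has no latent element, apply (M8c). Otherwise $h$ is a power of the latent element $w$, so $w$ is bounded modulo $Z_e$. If $w$ labels a loop, apply (M8d). If it belongs to an edge $e''$, then $e''\neq e$, and by (M2) $e''$ has the other side. So $w$ is also known modulo $Z_{e''}$. Hence it is bounded, and (M8a) applies.

\smallskip\noindent\emph{Step 2.} Let $\Delta$ be a component of $\Sigma$ minus the strings, with set of cusps $Y_\Delta$. By Step 1 and Lemma~\ref{chain}, \eqref{claim} holds within $\Delta$. Let $\Gamma$ be the stabilizer of $\Sigma$ modulo the fibre group. It follows that $\Gamma_\Delta$ embeds in $\bar V$.

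Take the union of the horoballs at $Y_\Delta$, the geodesics between points of $Y_\Delta$, and all horoballs that these geodesics meet. Its closed convex hull lies within a universal distance of it. The hull contains the axis, fixed point or horoball of every non-trivial element of $\Gamma_\Delta$. By the lower bounds in Subsection~\ref{sub:pieces}, its closed neighbourhood $X_\Delta$ of some computable radius satisfies \eqref{disp}. We take this radius to be at least $\rho'$.

Let $\hat d$ be the distance in $\HH$ in which travel inside horoballs is free. By Lemmas~\ref{chain} and \ref{gf}(1), $X_\Delta$ lies within computable $\hat d$-distance of the horoballs at $Y_\Delta$.

\smallskip\noindent\emph{Step 3.} The group $\Gamma$ acts on the tree whose vertices are the components $\Delta$ and whose edges are the strings. Suppose that two of the sets $X_\Delta$ meet, and apply Lemma~\ref{short}.

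In case (1), the short edge can be replaced by a boundedly long chain of cusps from $Y_\Delta$ to $Y_{\Delta'}$, with consecutive horoballs at bounded distance. In case (2), project the point to $\mathrm{CH}$. This gives a cusp $\xi$ with $d(\mathcal H_\xi,g\mathcal H_\xi)$ bounded, and we make $s_0$ a new white vertex over $\xi$. Either way we have a move (M8e) that does not change $\phi$. So the sets $X_\Delta$ are disjoint, and \eqref{claim} follows.

\smallskip

A reduced path between two white vertices of $\tilde B$ splits into subpaths lying in sheets. Consecutive sheets lie over different black vertices of $T$. So \eqref{claim} shows that $\tilde B\to T$ is injective on white vertices. Hence $\phi$ is an isomorphism, and $\tilde B\to T$ is bijective on white vertices. In particular every $\Lambda_a$ equals $P_a$, and there were no latent elements.

The neighbours of a black vertex of $T$ all lift to one sheet. The graph of near pairs has no cut vertex, so by \eqref{claim} they have a single common black neighbour. Thus $T$ lifts equivariantly to $\tilde B$, and the state is final.
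\end{proof}

From now on the bounded moves use this value of $D$. A \emph{run} is a sequence of moves from an initial state to a final state, with at most $k$ moves of types (M7a) and (M7b). Its \emph{outline} is the sequence of its shapes and moves, without the states.

\begin{lemma}\label{finite}
The outlines of all runs lie in a computable finite list. If $\rank G\le k$, there is a run whose collisions are all integral.
\end{lemma}

\begin{proof}
Let $s$ be the number of strings, and let $m\le s+1$ be the number of components of $B$ minus the strings. Order the pairs
\[
(2s+1-m,\ \ 2\,\#\text{edges}+\#\text{loops})
\]
lexicographically. Consider a move other than (M3), (M7a) and (M7b). It lowers this pair, or it keeps the graph, enlarges some $W_e$ and shrinks none. The move (M3) cannot occur twice in succession, and $\Z^2$ has no infinite ascending chain of subgroups. So there is no infinite sequence of shapes and moves with at most $k$ moves (M7a) and (M7b). Lemma~\ref{definable} and K\"onig's lemma give the first assertion.

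For the second, apply Proposition~\ref{progress} repeatedly to a viable initial state. Initially $\beta=k$. So by Lemma~\ref{epi} there are at most $k$ moves (M7a) and (M7b), and the process ends.
\end{proof}

\section{Collisions}\label{sec:coll}

Integrality of a collision is not a definable condition. In this section we replace it by one that can be decided.

\subsection{The life of a block}
Fix a collision in a run. Its \emph{block} consists of the vertices of the network, the edges at them, and their white ends. At later times the block is the image of this subgraph. It is connected, its vertex groups have finite index, and its edge groups have rank two.

A white vertex $b$ of the block is still called an \emph{anchor} if it has no glide and one of its sides carries no edge of the block. The edges on that side are \emph{outer}. By Lemma~\ref{closed}, an anchor inherits a known element $1\ne z_b\in\Lambda_b$, and an outer edge whose group contains a power of $z_b$.

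An element of $P_b^0$ is \emph{parallel} if it lies in the maximal cyclic subgroup containing $z_b$. The parallel elements of $\Lambda_b$ form a group $\Lambda_b^\parallel$, for which there are finitely many possibilities.

The \emph{life} of the block lasts until the first of the following events.
\begin{enumerate}
\item[(A1)] A black vertex of the block has just jumped, or has been merged with a non-explicit vertex from outside the block.
\item[(A2)] A white vertex of the block has just been merged with a vertex from outside. The group of the latter has finite index, or is a non-trivial subgroup of the fibre of a side carrying an edge of the block.
\item[(A3)] The groups $W_e$ of the outer edges at some anchor generate a group of rank two.
\item[(B)] The run is over, or the next move (M8c) pushes a non-parallel element along an outer edge.
\end{enumerate}
We say that the collision has \emph{type A} or \emph{type B} accordingly. The type and the length of the life can be read from the outline.

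\begin{lemma}\label{confined}
During the life of a block, only parallel elements are pushed from it to vertices outside it. Before an event (A1)--(A3), only the following enter it: the groups of explicit vertices, possibly twisted; elements supplied by markings or prescribed by a move; and parallel elements.
\end{lemma}

\begin{proof}
Pushes occur only when (M1) and (M2) do not apply. A black vertex of the block is full and has an edge of the block in each orbit of cusps. So at such times every edge that meets the block and does not belong to it is outer.

Until (A3) occurs, (M3) and (M5) carry only parallel elements along outer edges. So does (M4), since by Lemma~\ref{closed} the fibre of an outer side is parallel. For (M8c) this holds until (B) occurs. The move (M8e) uses only $\Lambda_b^\parallel$.

Suppose that (M6) applies to an outer edge $e=(b,u)$. If the piece is Seifert, then $u$ is vertical by \eqref{fibre}. As $e$ is wide, $E_e$ has rank two. If the piece is hyperbolic, then $u$ is large, and by (M2) it has absorbed the plain vertex of Lemma~\ref{closed}. Its group is therefore not a virtual fibre, and again $E_e$ has rank two. Since (M5) does not apply, $W_e=E_e$, so (A3) has already occurred.

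All other entries come from folds and loops. The remaining non-explicit ones are excluded by (A1) and (A2).
\end{proof}

The \emph{parameters} of the life are $x$ and the integers $\theta$ that describe the twists, markings and adjoined elements used in the block. For a finite set $S$ of primes, the \emph{$S$-hulls} of the groups of the block are
\[
R_v^S=R_vC_v^m,\qquad\Lambda_b^S=\Lambda_b(P_b^0)^m,
\]
where $m$ is a sufficiently divisible $S$-number. Each group has index prime to $S$ in its hull.

\begin{lemma}\label{hull}
Let $S$ be sufficiently large in terms of the outline. Change the parameters of a life without changing them modulo a sufficiently divisible $S$-number, keeping $q(x)$ regular. Then the same operations can be performed. They give the same shapes, the same $S$-hulls, and the same vertex groups outside the block.
\end{lemma}

\begin{proof}
Let $S$ contain the prime factors of all finite indices determined by the shapes. These include the indices between the various groups $C_v$, the indices of the $W_e$, and the divisibilities of the $z_b$.

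The collision may be started from the twisted groups with $C_v^{cq(x)}$ and $(P_b^0)^{cq(x)}$ added. The hulls of these groups are not affected by the change.

Taking hulls commutes with joins and conjugation. It also commutes with taking the preimage under $\iota_e$. Indeed, if $\iota_e(h)=rc$ with $r\in R_v$ and $c\in C_v^m$, then $r$ centralizes $C_v$ because $\iota_e(h)$ does. So $\iota_e(h)^n\in R_v$ for $n=[R_v^S:R_v]$, which is prime to $S$. Hence hulls commute with pushes of intersections, and so with saturation.

The hulls determine the groups $R_vC_v$, the orbits of $R_v$ on cusps, and the groups $\Lambda_b^\parallel$. The first two determine the shapes. By Lemma~\ref{confined} the last are all that the rest of the diagram receives.
\end{proof}

\subsection{Histories}
Let the collision have type B. Break each saturation into boundedly many steps. Each step is a push along one outer edge, or a saturation along all edges that are not outer edges of a living block.

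The \emph{history} of the block records the outline of its life, the groups $\Lambda_b^\parallel$ after each step, and the groups of the block at the end. At the end the state is saturated, and some $\Lambda_b$ has known bounded index. So all groups of the block then have bounded index, and there are finitely many possible histories.

By Lemma~\ref{confined} a history specifies, up to the parameters, everything that enters the block. So it makes sense to ask whether the block alone goes through a given history for given parameters. We call the history \emph{integral} if this happens for some parameters with $x\in\Z$.

\begin{proposition}\label{history}
It is decidable whether a history is integral.
\end{proposition}

\begin{proof}
Let $X$ be the set of $x\in\Zh$ for which the block can go through the history. By Lemma~\ref{definable} it is definable. We claim that there are a finite set $S$, containing the primes that divide the leading coefficient of $q$, and a product $h$ of distinct primitive irreducible factors of $q$, such that
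\begin{equation}\label{form}
X=\{x:\ q(x)\text{ is regular},\ (x_p)_{p\in S}\in U,\ h(x_p)\text{ is a unit for all }p\notin S\}.
\end{equation}
Here $U$ is the projection of $X$ to $\prod_{p\in S}\Z_p$. It is open, since a small change of these coordinates does not affect the collision. Given the claim, Lemma~\ref{dec} lets us find $S$ and $h$ by search, and Lemma~\ref{smooth} completes the proof.

Let $R_v$ and $\Lambda_b$ now denote the recorded last groups. Take $S$ as in Lemma~\ref{hull}, and containing the prime factors of their indices. Let $q(x)$ be regular and $(x_p)_{p\in S}\in U$. Choose $\theta$ so that at the primes of $S$ all parameters agree with those of a point of $X$. By Lemma~\ref{hull} the history is reproduced, except that the last groups may be subgroups of the recorded ones, of index prime to $S$.

Call $p\notin S$ \emph{bad} if it divides one of these indices. The block is connected and saturated, so a bad prime divides all of them. It therefore divides $q(x)$. Hence $x$ is congruent to a root $\alpha$ of $q$ modulo a prime of $\mathbb Q(\alpha)$ with residue field $\mathbb F_p$.

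The \emph{inputs} of a vertex are the generators that its group received other than by pushes inside the block, transported along the folds. We count $w_1(x)$ and $w_2(x)$ among them. Each input is a known element times an element of $C_v$, or of $P_b^0$, that depends affinely on the parameters. At each white vertex fix an element $z_b\in P_b^0$ that is the image of $w_1(x)$, or of a generator of one of the original groups $\Lambda_b^0$, and count it as an input. For $S$ large it is non-zero modulo $p$.

We assert that $p$ is bad if and only if there are cocycles
\[
\psi_v\colon R_vC_v\to\mathbb F_p,\qquad\psi_b\colon\Lambda_bP_b^0\to\mathbb F_p
\]
with the three properties below. The coefficients are twisted by the action on $C_v$, and glides act by $-1$.
\begin{enumerate}
\item $\psi_v$ is $1$ on a generator of $C_v$, and $\psi_b$ is $1$ on a fixed basis vector not proportional to $z_b$.
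\item They vanish on the inputs.
\item For each edge $e=(b,v)$ of the block, the linear form on $P_b^0\otimes\mathbb F_p$ induced by $\psi_v\circ\iota_e$ vanishes on $z_b$.
\end{enumerate}
If $p$ is bad, the last groups lie in subgroups of index $p$, and these are the zero sets of such cocycles. Property (3) follows from saturation. Conversely, given the cocycles, the forms $\psi_b$ and $\psi_v\circ\iota_e$ have the same kernel. So pushes preserve the zero sets, and the last groups lie in them.

Put $x=\alpha$. Then (1)--(3) form the reduction modulo $p$ of one system of linear equations over $\mathbb Q(\alpha)$, whose unknowns are the values of the cocycles on generators. The restriction of $\psi_b$ to $P_b^0$ is already determined by (1) and $z_b$. So $\theta$ occurs only in the constant terms, and affinely. Enlarge $S$ so that reduction preserves the ranks of all matrices involved.

Call $\alpha$ \emph{persistent} if the system is solvable for every $\theta$. Let $h$ be the product of the irreducible factors of $q$ whose roots are persistent. If $p\notin S$ divides $h(x)$, then $p$ is bad for all $\theta$, and $x\notin X$. Otherwise, for each of the finitely many $p\notin S$ dividing $q(x)$, some $\theta$ modulo $p$ makes the system unsolvable. By the Chinese remainder theorem $x\in X$. This proves \eqref{form}.
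\end{proof}

\begin{proposition}\label{sound}
Suppose that there is a run in which every collision of type B has an integral history. Then $\rank G\le k$.
\end{proposition}

\begin{proof}
Replace the life of each block of type B by one with the same history and $x\in\Z$. By Lemma~\ref{confined} nothing outside the block changes, and at the end of the life the block has the same groups as before.

Now treat the collisions of type A one at a time. Let $S$ be as in Lemma~\ref{hull}, and let it contain the prime factors of every index occurring in the present sequence of states. Replace $x$ by an integer congruent to it modulo a sufficiently divisible $S$-number. During the life, the groups of the block are then replaced by subgroups of index prime to $S$, and no other vertex group changes.

At the end of the life we recover the old groups by additional pushes. In case (A1), a black vertex has received $J$, or a non-trivial subgroup of $C_v$ whose index is an $S$-number. So its group equals the old one. In case (A2) the same holds for the white vertex, or for an adjacent black vertex after the fibre is pushed into it. In case (A3) it holds for the anchor after the old groups of the outer edges are pushed into it.

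If one end of an edge of the block has its old group, push the old edge group. Its index in $P^0$ is an $S$-number, so the other end regains its old group as well. The block is connected, so we return to the old state and continue the run.

In the end all collisions are integral. By Lemma~\ref{epi} we have a chain of epimorphisms from a free group of rank $k$ to the group of a final state, which maps onto $G$.
\end{proof}

\section{The rank of a 3-manifold group}\label{sec:proof}

In this section we prove Theorem~\ref{main}.

\begin{proof}[Proof of Theorem~\ref{main}]
Cap off boundary spheres, and cut $M$ along reducing spheres and compressing discs \cite{JT}. By Grushko's theorem we may assume that $M$ is irreducible with incompressible boundary. It suffices to decide, for given $k$, whether $\rank G\le k$.

\smallskip\noindent\emph{Case 1: $M$ is as in Section~\ref{sec:basic}.} List the outlines by Lemma~\ref{finite}. For each, list by Proposition~\ref{history} all ways of assigning integral histories to its collisions of type B. By Lemma~\ref{definable}, the existence of a run with a given outline and given histories is a first-order sentence. Lemma~\ref{dec} decides it.

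If one of these sentences is true, then $\rank G\le k$ by Proposition~\ref{sound}. If $\rank G\le k$, then one of them is true by Lemma~\ref{finite}.

\smallskip\noindent\emph{Case 2: $M$ is hyperbolic without cusps.} Then $G$ is a torsion-free word-hyperbolic Kleinian group, and its rank is computable by \cite{KW3}.

\smallskip\noindent\emph{Case 3: $M$ is a closed Seifert manifold with hyperbolic base.} The group $\bar G=G/Z$ acts cocompactly on $\HH^2$. We first compute a finite list that contains every generating $k$-tuple of $\bar G$, up to Nielsen equivalence and conjugation.

Suppose that the tuple is equivalent to $(A_1,\dots,A_m,t_1,\dots,t_r)$, where each subtuple $A_i$ is conjugate into a known finite set. We start with $m=1$ and $A_1$ empty. Let $\Gamma=\langle A_1\rangle*\dots*\langle A_m\rangle*F_r$ act on its Bass--Serre tree. The groups $\langle A_i\rangle$ are quasiconvex with computable constants \cite{Kap}. So neighbourhoods of the convex hulls of their orbits satisfy \eqref{disp}, and lie at computable distance from these orbits.

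If the tree has an edge, two of these sets meet. Otherwise $\Gamma\cong\bar G$, which is one-ended, so one of the sets would be all of $\HH^2$. Lemma~\ref{short} now provides Nielsen moves after which two subtuples can be joined, or some $t_j$ can be added to a subtuple or made into a new one. The new bounds are computable and $m+2r$ drops. This produces the list.

Discard the tuples that do not generate $\bar G$. As in the proof of Lemma~\ref{join}, a lift of a remaining tuple generates $G$ exactly when certain computable affine forms in the exponents of the fibre have greatest common divisor $1$. Smith normal form decides whether this can happen.

\smallskip\noindent\emph{Case 4: the remaining manifolds.} Finite groups are treated by inspection. The rank is two for $T^2\times I$, for $\mathrm K$, and for Seifert manifolds over a Euclidean sphere with three cone points. There remain torus bundles and unions of two copies of $\mathrm K$, whose rank is two or three.

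A torus bundle with monodromy $A$ has rank two exactly when $\det(v,Av)=\pm1$ for some $v\in\Z^2$, and this is decidable \cite{LM}. For a union of two copies of $\mathrm K$ we have $G/P^0\cong\Z/2*\Z/2$. By Grushko's theorem a generating pair is Nielsen equivalent to a pair of glides, one from each copy, and we may replace them by their primitive roots. Such a pair generates exactly when $\kappa_1^2$ and $\kappa_2^2$ generate $P^0$ as a normal subgroup of $G$, which can be checked.
\end{proof}

\end{document}
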